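\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\bdone}{{\boldsymbol{1}}}
\newcommand{\bdnot}{{\boldsymbol{0}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem{example}{Example}

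\begin{document}

\title[An $L^2$ Levinson theorem]{An $L^2$ Levinson theorem for block Jacobi matrices and waveguides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotics of solutions, at almost every energy, for an arbitrary square summable perturbation of an arbitrary periodic block Jacobi matrix. Every solution that does not grow exponentially is asymptotic to a combination of Bloch waves, up to slowly varying unitary phases that never mix waves of different group velocities. This gives pointwise Szeg\H{o} asymptotics for matrix orthogonal polynomials and the exact multiplicity of the absolutely continuous spectrum. The same asymptotics hold in waveguides with $L^2$ potentials. The main step is a nonlinear Carleson inequality for pseudo-unitary systems with any number of velocities.
\end{abstract}
\maketitle

\section{Introduction and results}

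Let $A_n,B_n$ be bounded sequences of $l\times l$ matrices, with $A_n$ invertible and $B_n$ Hermitian. They determine the block Jacobi matrix
\begin{equation*}
J=\begin{pmatrix}
B_1&A_1&\bdnot&\\
A_1^*&B_2&A_2&\ddots\\
\bdnot&A_2^*&B_3&\ddots\\
&\ddots&\ddots&\ddots\end{pmatrix},
\end{equation*}
its $l\times l$ spectral measure $d\mu=w(x)\,dx+d\mu_s$, and the right orthonormal polynomials $p_n$ (see \cite{DPS}). We study the $2l$-dimensional space of solutions of
\begin{equation}\label{eq}
A_{n-1}^*u_{n-1}+B_nu_n+A_nu_{n+1}=xu_n,\quad n\ge1,
\end{equation}
where $A_0=\bdone$. For real $x$, the columns of $p_{n-1}(x)^*$ are solutions, and the \emph{current} $2\imag(u_n^*A_nu_{n+1})$ does not depend on $n$, so it is a Hermitian form on this space.

Let $J^0$ be a block Jacobi matrix whose parameters $A^0_n,B^0_n$ have period $N_0$. A Bloch wave is a solution of the corresponding equation with $u_{n+N_0}=e^{-i\theta}u_n$ and $\theta$ real. For all but countably many real $x$ the following holds (see Lemma~\ref{floquet}). The Bloch waves span a space $\cB(x)$ of even dimension $2r(x)$, and each $\theta$ is locally an analytic function of $x$. Grouping the waves by the value of $\theta'(x)$, that is, by group velocity, we get a decomposition $\cB(x)=\bigoplus_j\cB_j(x)$. It is orthogonal for the current, and the current is definite on each summand.

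\begin{definition}
A phase is a linear map of $\cB(x)$ that preserves the current and each of the spaces $\cB_j(x)$.
\end{definition}

\begin{theorem}\label{thm1}
Assume that $J^0$ is periodic and
\begin{equation}\label{l2}
\sum_{n=1}^\infty\left[\norm{A_n-A_n^0}^2+\norm{B_n-B_n^0}^2\right]<\infty.
\end{equation}
Then for Lebesgue almost every real $x$, with $r=r(x)$, the solution space of \eqref{eq} is a direct sum $\cV_-\oplus\cV_0\oplus\cV_+$ of spaces of dimensions $l-r$, $2r$, $l-r$, and:
\begin{itemize}
\item[(i)] For nonzero $u$ in $\cV_-$ or $\cV_+$, the quantity $\norm{u_n}+\norm{u_{n+1}}$ decays or grows exponentially, respectively.
\item[(ii)] There are a current-preserving isomorphism $W:\cV_0\to\cB(x)$ and phases $U_n$, with $U_{n+1}-U_n\to\bdnot$, such that
\begin{equation*}
u_n=(U_nWu)_n+o(1)\quad\text{for all }u\in\cV_0.
\end{equation*}
\item[(iii)] $\rank w(x)=r(x)$.
\end{itemize}
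\end{theorem}

So at almost every energy all polynomially bounded solutions are bounded, and the current carried at each separate velocity has a limit. By (iii), the absolutely continuous parts of $J$ and $J^0$ are unitarily equivalent.

The basic example is the Schr\"odinger operator on a strip of width $l$ with an $\ell^2$ potential. Here $A_n=\bdone$, and $B_n^0$ is the transverse Laplacian, with simple eigenvalues $\lambda_j$ and eigenvectors $e_j$. For almost every $x$, each open channel $x=\lambda_j+2\cos\theta_j$ has two solutions
\begin{equation*}
u_n=\exp(\pm in\theta_j+i\varphi^\pm_{j,n})\,e_j+o(1)
\end{equation*}
with real $\varphi^\pm_{j,n}$ whose increments tend to $0$.

For $\ell^1$ perturbations, (i) and (ii) hold with $U_n=\bdone$ by the discrete Levinson theorem \cite{BL}; see \cite{K3} for the free block case. For scalar Schr\"odinger operators with potentials in $L^p$, $p<2$, almost everywhere asymptotics were found by Christ and Kiselev \cite{CK}. At $p=2$, sum rules show that the absolutely continuous spectrum is preserved: see \cite{DK} for the scalar case, \cite{Killip} for scalar periodic backgrounds, \cite{DKS} for the free block case, and \cite{D1} for strips. They do not bound solutions at individual energies.

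Next we turn to the polynomials. Replacing $A_n,B_n$ by $\sigma_n^*A_n\sigma_{n+1}$, $\sigma_n^*B_n\sigma_n$, with $\sigma_n$ unitary and $\sigma_1=\bdone$, gives an \emph{equivalent} matrix. It has the same measure $\mu$, and its polynomials are $p_n\sigma_{n+1}$. The representatives of type $1$, $2$, $3$ are those in which, respectively, all $A_n$ are positive, all $A_1\cdots A_n$ are positive, or all $A_n$ are lower triangular with positive diagonal. If $A_nA_n^*\to\bdone$ and $B_n\to\bdnot$, then all three have $A_n\to\bdone$, by \cite{DPS} and Kozhan \cite{K1}.

\begin{theorem}\label{thm2}
Assume that $\sum_n\left[\norm{\bdone-A_nA_n^*}^2+\norm{B_n}^2\right]<\infty$ and that $J$ is of type $1$, $2$ or $3$. Then for almost every $x=2\cos\theta$, $0<\theta<\pi$, there are unitary matrices $U_n^\pm(x)$ with $U^\pm_{n+1}-U^\pm_n\to\bdnot$ such that
\begin{equation*}
p_n(x)=\frac{w(x)^{-1/2}}{\sqrt{4\pi\sin\theta}}\left(e^{in\theta}U_n^+(x)+e^{-in\theta}U_n^-(x)\right)+o(1).
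\end{equation*}
\end{theorem}

By the matrix Killip--Simon theorem \cite{DKS}, this covers the whole matrix Szeg\H{o} class, where asymptotics were known off the spectrum and in the mean \cite{AN,K2}.

The number of channels may also be infinite. Let $H$ be a self-adjoint operator that is bounded below and has compact resolvent, with distinct eigenvalues $\lambda_j$ and eigenprojections $\Pi_j$. Let $V(t)$ be a strongly measurable family of bounded self-adjoint operators. By a solution of
\begin{equation}\label{guide}
-u''(t)+Hu(t)+V(t)u(t)=xu(t)
\end{equation}
we mean a vector-valued $C^1$ function on a half-line $(t_0,\infty)$ that satisfies the projection of \eqref{guide} onto each $\Ran\Pi_j$. If $H$ is the Dirichlet Laplacian of a bounded domain, this is the Schr\"odinger equation in a cylinder.

\begin{theorem}\label{thm3}
Assume $\int_0^\infty\norm{V(t)}^2dt<\infty$. Then for almost every real $x$ there are unitary operators $U_j^\pm(t)$ on $\Ran\Pi_j$ such that every polynomially bounded solution of \eqref{guide} satisfies
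\begin{equation*}
u(t)=\sum_{\lambda_j<x}\sum_\pm e^{\pm it\sqrt{x-\lambda_j}}\,U_j^\pm(t)c_j^\pm+o(1),\quad t\to\infty,
\end{equation*}
with constant vectors $c_j^\pm\in\Ran\Pi_j$. Every choice of these vectors occurs. Moreover, $U_j^\pm(t+s)-U_j^\pm(t)\to\bdnot$ uniformly for $|s|\le1$.
\end{theorem}

All three results come from one maximal inequality. Split $\mathbb{C}^d=E_1\oplus\dots\oplus E_\nu$ into consecutive coordinate blocks, and let $\cU$ be the group of block diagonal unitary matrices. Let $\theta_1,\dots,\theta_\nu$ be holomorphic in a disc $\cO$ centered at $x_0\in\mathbb{R}$ and real on $\cO\cap\mathbb{R}$, with nonzero derivatives $\theta_1'(x_0)>\dots>\theta_\nu'(x_0)$. Given constant unitaries $\tau_j$ on $E_j$, put
\begin{equation}\label{Delta}
\Delta(z)=\bigoplus_je^{-i\theta_j(z)}\tau_j,\qquad Q=\bigoplus_j\operatorname{sgn}\theta_j'(x_0)\,\bdone_{E_j}.
\end{equation}

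\begin{theorem}\label{thm4}
Let $M_n$, $n\ge1$, be holomorphic in $\cO$, with $M_n^*QM_n=Q$ on $\cO\cap\mathbb{R}$. Put $\eps_n=\sup_\cO\norm{M_n-\Delta}$ and $T_n=M_n\cdots M_1$, and assume $\cE=\sum\eps_n^2<\infty$. There are an interval $I_0$ centered at $x_0$ and a constant $C$, depending only on $\Delta$ and $\cO$, such that
\begin{equation}\label{weak}
\Big|\Big\{x\in I_0:\ \sup_n\dist(T_n(x),\cU)>\lambda\Big\}\Big|\le C\lambda^{-2}\cE,\qquad0<\lambda\le1.
\end{equation}
For almost every $x\in I_0$ there are $U_n\in\cU$ such that $U_n^{-1}T_n(x)$ converges.
\end{theorem}

The linearization of \eqref{weak} is the weak $L^2$ bound for the maximal partial sums of Fourier series. Muscalu, Tao and Thiele \cite{MTT} conjectured a nonlinear bound of this kind for $2\times2$ Dirac systems and proved it in a Cantor group model. Almost everywhere convergence for those systems is the subject of Poltoratski's paper \cite{P1}; see \cite[Section 1.5]{BN} concerning an error found in it, and \cite{BD,Mn,P2} for related work. These papers deal with one channel, where backscattering is the only interaction, and we use none of their results. With several channels, waves moving in the same direction also exchange current. Boundedness of solutions says nothing about this exchange, which has to be controlled together with backscattering.

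\begin{remarks}
1. The exponent $2$ is optimal. For each $p>2$ there are scalar $\ell^p$ potentials with no absolutely continuous spectrum \cite{KLS}.
\smallskip

2. The phases cannot be dropped, and waves of equal velocity cannot be separated; see the example at the end of Section 2. For $2\times2$ Dirac systems, Denisov \cite{D2} has shown that the phases can diverge even though the first-order WKB correction vanishes.
\smallskip

3. The selection of time--frequency rectangles below follows Carleson \cite{C}; see also \cite{LT}. In place of orthogonality we use certain sums of logarithms of indefinite singular values, which are superadditive in $n$ and superharmonic in the spectral parameter. They play the role of the swapping function of \cite{MTT}, and are related in spirit to the entropy function of \cite{BD}. The singular values themselves go back to Potapov \cite{Pot}.
\end{remarks}

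\section{Proofs of the results}

Write $Q=\diag(q_1,\dots,q_d)$, so that $q_a=1$ for $a\le d_+$ and $q_a=-1$ for $a>d_+$. Put $M^\#=QM^*Q$, and let $M_{[m]}$ be the upper left $m\times m$ corner of $M$. Call an invertible $M$ \emph{expanding} if $M^*QM-Q>0$. Products of expanding matrices are expanding. The following lemma is proved in the Appendix.

\begin{lemma}\label{key}
If $M$ is expanding, then $M^\#M$ has positive eigenvalues $\rho_1\ge\dots\ge\rho_d$. For $0\le m\le d$ put
\begin{equation*}
\Sigma_m(M)=\sum_{a\le m}\log\rho_a,\qquad L_m(M)=\Sigma_{d_+}(M)-\Sigma_m(M).
\end{equation*}
Then $L_m(M'M)\ge L_m(M')+L_m(M)$ for expanding $M,M'$. If $M(z)$ is holomorphic and expanding, then $L_m(M(z))$ is continuous and superharmonic.
\end{lemma}

We begin with Theorem~\ref{thm4}, and write $z=x+iy$. After shrinking $\cO$ and rescaling, we may assume that $\cO=\{|z|<20\}$, that the $\theta_j$ are bounded, and that
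\begin{equation*}
\imag\theta_j-\imag\theta_{j+1}\ge cy,\qquad|\imag\theta_j|\ge cy\qquad(y>0).
\end{equation*}
Put $I_0=[-\frac12,\frac12)$ and $\Omega=\{|z|<10,\ y>0\}$. The positive constants $c,C$, and those implied by $O(\cdot)$, depend only on $\Delta$.

Fix $0<\delta\le\delta_0$, where $\delta_0$ is a small constant. In Lemmas~\ref{frames}--\ref{tree} we assume that
\begin{equation}\label{small}
0<\sqrt\cE\le c_0\delta,\qquad M_n=\Delta\ \text{ for }n\in\mathbb{Z}\setminus[1,N].
\end{equation}
The small constant $c_0\le1$ is chosen last, and no constant depends on $N$. For $s\le t$ let $M_{s,t}=M_t\cdots M_{s+1}$ and $M_{t,s}=M_{s,t}^{-1}$. The function $M_n^\#M_n-\Delta^\#\Delta$ vanishes on the real line, and its gradient in $\Omega$ is $O(\eps_n)$. Hence
\begin{equation}\label{onestep}
M_n^\#M_n=\bigoplus_je^{2\imag\theta_j}\bdone_{E_j}+O(\eps_ny),
\end{equation}
and $M_n$ is expanding in $\Omega$.

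If a subspace is the graph of an operator $X$ over a coordinate subspace, we call $\norm X$ its \emph{slope}; otherwise the slope is $\infty$. Suppose that $M=\diag(P_1,P_2)+O(\eta)$ with $\eta$ small, that $P_1^{\pm1},P_2$ are $O(1)$, and that $\norm{P_2}\norm{P_1^{-1}}\le1-\kappa$. If $\norm X\le1$, then $M$ maps the graph of $X$ to the graph of $X'=(M_{21}+M_{22}X)(M_{11}+M_{12}X)^{-1}$, and
\begin{equation}\label{graph}
\norm{X'}\le(1-\kappa)\norm X+C\eta.
\end{equation}

Let $E_{\le j}=E_1\oplus\dots\oplus E_j$, and define $E_{\ge j}$ similarly. For $z\in\Omega$, let $\beta(z)$ be the supremum, over $j$ and $n\in\mathbb{Z}$, of the slopes of $M_{0,n}E_{\le j}$ over $E_{\le j}$ and of $M_{N,n}E_{\ge j}$ over $E_{\ge j}$. Only $0\le n\le N$ matter, because $\Delta$ decreases slopes of the first kind and $\Delta^{-1}$ those of the second. If $y\ge1/16$, then by \eqref{graph} the slopes at $n$ are $O(\tilde\eps_n)$, where
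\begin{equation}\label{top}
\tilde\eps_n=\sum_ke^{-c|n-k|}\eps_k,\qquad\sum_n\tilde\eps_n^2\le C\cE.
\end{equation}
In particular $\beta(z)\le C\sqrt\cE\le\delta$ for such $z$.

Suppose $\beta(z)\le\delta$. Then $E_{j,n}=M_{0,n}E_{\le j}\cap M_{N,n}E_{\ge j}$ is a graph over $E_j$ of slope $O(\beta(z))$, and $M_nE_{j,n-1}=E_{j,n}$. Normalizing the graph maps, we obtain matrices $F_n=\bdone+O(\beta(z))$ such that $F_nE_j=E_{j,n}$ and
\begin{equation*}
G_n:=F_n^*QF_n=Q+\Gamma_n,
\end{equation*}
where the diagonal blocks of $\Gamma_n$ vanish. For $y\ge1/16$ we even have $F_n=\bdone+O(\tilde\eps_n)$. Put
\begin{equation*}
\Theta=\bigoplus_jj\bdone_{E_j},\qquad S_n=QF_n\Theta F_n^{-1},\qquad\imag S_n=\frac{S_n-S_n^*}{2i}.
\end{equation*}
The matrix $QS_n$ has the eigenspace $E_{j,n}$ for the eigenvalue $j$, so $S_n$ is holomorphic near $z$. Also $F_n^*(S_n-S_n^*)F_n=\Gamma_n\Theta-\Theta\Gamma_n$. Therefore
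\begin{equation}\label{S}
c\beta(z)\le\max_{0\le n\le N}\norm{S_n-Q\Theta}\le C\beta(z),\qquad\norm{\imag S_n}\le C\norm{\Gamma_n}.
\end{equation}
Our aim is to show that for most $x$ the bound $\beta(x+iy)\le\delta$ persists as $y\to0$.

\begin{lemma}\label{frames}
Let $z\in\Omega$ and $\beta(z)\le b$, where $\sqrt\cE\le b\le\delta$. In \textup{(ii)} and \textup{(iii)} assume also that $x\in I_0$ and $y\le1$.
\begin{itemize}
\item[(i)] The matrix $D_n=F_n^{-1}M_nF_{n-1}$ is block diagonal. Up to $O(by)$, its $j$-th block is $e^{\imag\theta_j(z)}$ times a unitary matrix.
\item[(ii)] If $|\zeta-z|\le3y$ and $\imag\zeta\ge y/32$, then $\beta(\zeta)\le Cb$.
\item[(iii)] If $|n-m|y\le1$, there is a matrix $P=O(1)$ such that
\begin{equation*}
S_n(z')=P^*S_m(z')P+O(by'/y)
\end{equation*}
for all $z'=x+iy'$ with $0<y'\le y$ and $\beta(z')\le b$.
\end{itemize}
\end{lemma}

\begin{proof}
Evaluate the form $M_n^*QM_n-Q$, which is $O(y)$, on $F_{n-1}v$ with $v\in E_j$. By \eqref{onestep},
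\begin{equation*}
\norm{D_nv}^2-\norm v^2=\big(e^{2\imag\theta_j}-1+O(by)\big)\norm v^2.
\end{equation*}
The polar decomposition gives (i).

For $|\zeta-z|\le3y$ we have $M_n(z)^{-1}M_n(\zeta)=\Delta(z)^{-1}\Delta(\zeta)+O(\eps_ny)$. This matrix is $\bdone+O(y)$, so conjugation by $F_{n-1}(z)$ changes it by $O(by)$. With (i) we get
\begin{equation}\label{moved}
F_n(z)^{-1}M_n(\zeta)F_{n-1}(z)=U\bigoplus_je^{\imag\theta_j(\zeta)}\bdone_{E_j}+O(by)
\end{equation}
for some $U\in\cU$ depending on $n$ and $\zeta$. If $\imag\zeta\ge y/32$, apply \eqref{graph} to these matrices with $\kappa=cy$ and $\eta=by$, starting from $n=0$. Do the same for their inverses, starting from $n=N$. All slopes stay $O(b)$, which proves (ii).

Let $P(\zeta)=M_{n,m}(\zeta)$ and $P=P(x)$. Multiply at most $1/y$ of the relations \eqref{moved}. This shows that for $|\zeta-x|\le y$ the matrices $P(\zeta)^{\pm1}$ are $O(1)$ and are block diagonal up to $O(b)$. So $Y(\zeta)=P(\zeta)P^{-1}$ satisfies $Y-\bdone=O(1)$ and $[Y,\Theta]=O(b)$. Both functions vanish at $x$, so by the Schwarz lemma they are $O(y'/y)$ and $O(by'/y)$ at $z'$. Since $QS_m(z')=\Theta+O(b)$, it follows that $[Y,QS_m]=O(by'/y)$ at $z'$. Thus, at this point,
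\begin{equation*}
QS_n=P^{-1}Y^{-1}QS_mYP=P^{-1}QS_mP+O(by'/y).
\end{equation*}
As $QP^{-1}Q=P^*$, this is (iii).
\end{proof}

Put $L=\sum_mL_m$, where $m$ runs over $0$ and the numbers $\dim E_{\le j}$. Note that $d_+$ is one of these values. Part (i) of the next lemma measures the gain in superadditivity, and part (ii) is a sum rule.

\begin{lemma}\label{gain}
\textup{(i)} Let $\beta(z)\le\delta$, $s<n<t$, and $Y=y\min(n-s,t-n)\ge C$. Then at $z$
\begin{equation*}
L(M_{s,t})-L(M_{s,n})-L(M_{n,t})\ge c\norm{\imag S_n}^2-C\delta^2e^{-cY}.
\end{equation*}

\textup{(ii)} There are harmonic functions $g_n\le L(M_n)$ on $\Omega$ such that, if $-s$ and $t$ are large enough,
\begin{equation*}
L(M_{s,t}(4i))\le\sum_{s<n\le t}g_n(4i)+C\cE.
\end{equation*}
\end{lemma}

\begin{proof}
Let $D=D_t\cdots D_{s+1}$ and $\eta=e^{-c(t-s)y}$. We first show that for small $\eta$, and $m$ as in the definition of $L$,
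\begin{equation}\label{far}
\Sigma_m(M_{s,t})=2\log|\det D_{[m]}|+\log|\det(G_s^{-1})_{[m]}|+\log|\det(G_t)_{[m]}|+O(\delta^2\eta).
\end{equation}
The matrix $M_{s,t}^\#M_{s,t}$ is similar to $G_s^{-1}D^*G_tD$, and $e^{\Sigma_m}$ is the spectral radius of its $m$-th exterior power. Split $\bigwedge^m\mathbb{C}^d$ into the span of $e_1\wedge\dots\wedge e_m$ and its orthogonal complement. By Lemma~\ref{frames}(i), $\bigwedge^mD=\det D_{[m]}\cdot(1\oplus R)$ with $\norm R\le\eta$. The matrices $\bigwedge^mG_s^{-1}$ and $\bigwedge^mG_t$ equal the diagonal matrix $\bigwedge^mQ$ up to $O(\delta)$. Hence
\begin{equation*}
\frac{\bigwedge^m(G_s^{-1}D^*G_tD)}{|\det D_{[m]}|^2}=
\begin{pmatrix}\alpha+O(\delta^2\eta)&O(\delta\eta)\\O(\delta)&O(\eta)\end{pmatrix},
\end{equation*}
where $\alpha=\det(G_s^{-1})_{[m]}\det(G_t)_{[m]}=1+O(\delta)$. One eigenvalue of this matrix is near $1$ and the others are small. By the Schur complement formula, the former is $\alpha+O(\delta^2\eta)$. This proves \eqref{far}.

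Apply \eqref{far} to the three intervals in (i). The terms with $D$, $G_s$ and $G_t$ cancel. Write $\Gamma_n=(\gamma_{ab})$. Expansion to second order gives
\begin{equation*}
\log|\det(G_n)_{[m]}|+\log|\det(G_n^{-1})_{[m]}|=\sum_{a\le m<b}q_aq_b|\gamma_{ab}|^2+O(\norm{\Gamma_n}^3).
\end{equation*}
So, up to $O(\norm{\Gamma_n}^3+\delta^2e^{-cY})$, the quantity $L_m(M_{s,t})-L_m(M_{s,n})-L_m(M_{n,t})$ equals
\begin{align*}
&\sum_{a\le m<b\le d_+}|\gamma_{ab}|^2+\sum_{m<a\le d_+<b}|\gamma_{ab}|^2&&\text{if }m\le d_+,\\
&\sum_{d_+<a\le m<b}|\gamma_{ab}|^2+\sum_{a\le d_+<b\le m}|\gamma_{ab}|^2&&\text{if }m\ge d_+.
\end{align*}
Every pair $a<b$ from different blocks occurs here for some $m$. Since $\norm{\Gamma_n}\le C\delta$, summing over $m$ and using \eqref{S} proves (i).

Put $f_{m,n}=2\log|\det(M_n)_{[m]}|$, which is harmonic in $\Omega$. The gaps between the distinct eigenvalues of the main term of \eqref{onestep} are at least $cy$. Hence the spectral subspace of $M_n^\#M_n$ for its $m$ largest eigenvalues has slope $O(\eps_n)$. In graph coordinates, $M_n^\#M_n$ acts on it by the matrix $(M_n^\#)_{[m]}(M_n)_{[m]}+O(\eps_n^2)$. Thus $\Sigma_m(M_n)=f_{m,n}+O(\eps_n^2)$, and
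\begin{equation*}
g_n:=\sum_m(f_{d_+,n}-f_{m,n})-C\eps_n^2\le L(M_n).
\end{equation*}
Now let $z=4i$ and $m=\dim E_{\le j}$. In graph coordinates, $M_n$ maps $M_{0,n-1}E_{\le j}$ to $M_{0,n}E_{\le j}$ by the matrix $(M_n)_{[m]}+O(\eps_n\tilde\eps_{n-1})$. Moreover, $F_n\to\bdone$ as $|n|\to\infty$. So \eqref{far} and \eqref{top} give
\begin{equation*}
\Sigma_m(M_{s,t})=\sum_{s<n\le t}f_{m,n}+O(\cE)+o(1)\quad\text{as }-s,t\to\infty,
\end{equation*}
and (ii) follows.
\end{proof}

Dyadic intervals will be the half-open intervals obtained from $I_0$ by repeated bisection. For such an $I$, with center $x_I$, define three nested boxes
\begin{equation*}
R_a(I)=\big\{|x-x_I|\le(1+\tfrac a2)|I|,\ \ 2^{-a-1}|I|\le y\le a|I|\big\},\quad a=1,2,3.
\end{equation*}
Call $I$ \emph{good} if $\beta\le\delta$ on $R_3(I)$. For good $I$ and $0\le n\le N$ put
\begin{equation*}
s(I,n)=\max_{R_2(I)}\norm{\imag S_n}.
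\end{equation*}
The gradient estimate for the harmonic function $\imag S_n$ bounds $S_n'$, and gives
\begin{equation}\label{osc}
\norm{S_n(z)-S_n(z')}\le Cs(I,n),\qquad z,z'\in R_1(I).
\end{equation}
Let $\delta_k=2^{-k}\delta$. A \emph{$k$-pair} is a pair $(I,n)$ with $I$ good, $0\le n\le N$, and $s(I,n)>\delta_k$. Its \emph{window} is $\omega=[n-2^k/|I|,\,n+2^k/|I|]$, and its \emph{rectangle} is $I\times\omega$. The next lemma replaces Bessel's inequality.

\begin{lemma}\label{count}
If $k\ge C$, then every family $\cP$ of $k$-pairs with disjoint rectangles satisfies
\begin{equation*}
\sum_{(I,n)\in\cP}|I|\le Ck\,\delta_k^{-2}\cE.
\end{equation*}
\end{lemma}

\begin{proof}
We may take $\cP$ finite. Let $(I,n)\in\cP$. By \eqref{S} and Cauchy's estimate, there is a closed disc $K_{I,n}\subset R_3(I)$, of radius $c2^{-k}|I|$ and with center in $R_2(I)$, on which $\norm{\imag S_n}\ge\delta_k/2$.

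Run a planar Brownian motion from $4i$ until it leaves $\Omega$. The Green function of $\Omega$ with pole at the center of $K_{I,n}$ is at least $c|I|$ at $4i$, and at most $Ck$ on $\partial K_{I,n}$. So the path visits $K_{I,n}$ with probability at least $c|I|/k$. From any point of this disc, it leaves $\Omega$ through $I$ with probability at least $c$. Let $\mathcal N$ be the number of pairs in $\cP$ for which the path visits $K_{I,n}$ and leaves through $I$. Then
\begin{equation}\label{lower}
\mathbb{E}\,\mathcal N\ge\frac ck\sum_\cP|I|.
\end{equation}

Choose $s,t$ as in Lemma~\ref{gain}(ii), with all windows inside $(s,t)$. For a set of integers $\Lambda=\{s=n_0<n_1<\dots<n_p=t\}$ put
\begin{equation*}
\Phi_\Lambda=\sum_{a=1}^pL(M_{n_{a-1},n_a})-\sum_{s<n\le t}g_n.
\end{equation*}
By Lemmas~\ref{key} and~\ref{gain}(ii), $\Phi_\Lambda$ is nonnegative and superharmonic in $\Omega$, and $\Phi_{\{s,t\}}(4i)\le C\cE$.

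Start with $\Lambda=\{s,t\}$. When the path first visits $K_{I,n}$, insert $n$ into $\Lambda$, unless $\Lambda$ already meets the window of $(I,n)$. Simultaneous visits are treated in a fixed order. At an insertion, Lemma~\ref{gain}(i) applies with $Y\ge2^{k-4}$. Since $k$ is large, the value of $\Phi_\Lambda$ at the current point drops by at least $c\delta_k^2$. Between insertions this value, set to $0$ after the exit, is a nonnegative supermartingale. There are at most $\#\cP$ insertions, so optional stopping shows that their expected number is at most $C\delta_k^{-2}\cE$.

Finally, the intervals $I$ of the pairs counted by $\mathcal N$ all contain the exit point, so their windows are disjoint. Each of these windows contains an inserted point. Hence $\mathcal N$ does not exceed the number of insertions, and \eqref{lower} completes the proof.
\end{proof}

For $x\in I_0$ and $h\ge0$, let $I_h(x)$ be the dyadic interval of length $2^{-h}$ containing $x$, and let $z_h=x+2^{-h}i$.

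\begin{lemma}\label{tree}
Let $I$ be dyadic, $0\le m\le N$, and $\eta,t>0$. Call a dyadic $I'\subset I$ admissible if every dyadic $I''$ with $I'\subset I''\subset I$ is good and has $s(I'',m)\le\eta$. Let $X(I,m,\eta,t)$ be the set of $x\in I$ such that
\begin{equation*}
\norm{S_m(z_h)-S_m(x+i|I|)}>t\eta
\end{equation*}
for some $h$ with $I_h(x)$ admissible. Then $|X(I,m,\eta,t)|\le Ce^{-ct}|I|$.
\end{lemma}

\begin{proof}
Write $z_I=x_I+i|I|$. By \eqref{osc}, the set is covered by the maximal admissible $I'$ with $\norm{S_m(z_{I'})-S_m(z_I)}>(t-C)\eta$. These are disjoint. Take finitely many of them, and put
\begin{equation*}
\phi(x)=\min_{I'}\big(\tfrac12|I'|+|x-x_{I'}|\big).
\end{equation*}
The region $\{\phi(x)\le y\le|I|\}$ is covered by the boxes $R_1(I'')$ with $I''$ admissible, and its top lies in $R_1(I)$. For a unit vector $v$ let
\begin{equation*}
g(z)=\pm\frac{v^*(S_m(z)-S_m(z_I))v}{4\eta}.
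\end{equation*}
Then $g$ is holomorphic with $|\imag g|\le\frac12$ on the region, and $|g|\le C$ on its top. By Cauchy's theorem, the integral of $e^g\,dz$ along the graph of $\phi$ over $\{\phi<|I|\}$ equals the integral along the top. On the graph, the argument of $e^g\,dz$ is at most $\frac12+\frac\pi4<\frac\pi2$ in absolute value. Taking real parts, we get
\begin{equation*}
\int_{\phi<|I|}e^{\real g(x+i\phi(x))}dx\le C|I|.
\end{equation*}
If $x$ is in the middle half of one of our $I'$, then $\frac14|I'|\le\phi(x)\le\frac34|I'|$, so $x+i\phi(x)\in R_1(I')$. By \eqref{osc} and polarization, $\real g\ge ct-C$ at this point for some sign and some $v$ from a fixed finite set. Thus $\sum|I'|\le Ce^{-ct}|I|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm4}]
Assume \eqref{small} for the moment. Let $k_0$ be a large constant, to be chosen below. For each $k\ge k_0$, go through the $k$-pairs in order of decreasing $|I|$, and select a pair if its rectangle misses those already selected. Call the selected family $\cP_k$. For every $k$-pair $(I,n)$,
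\begin{equation}\label{maximal}
\text{there is }(I',m)\in\cP_k\text{ with }I'\supset I\text{ and }|n-m|\le2^{k+1}/|I|.
\end{equation}
Put
\begin{equation*}
X=\bigcup_{(I,m)\in\cP_{k_0}}I\ \ \cup\ \bigcup_{k\ge k_0}\ \bigcup_{(I,m)\in\cP_{k+1}}X(I,m,\delta_k,C_1k).
\end{equation*}
By Lemmas~\ref{count} and~\ref{tree}, we can fix $C_1$, independently of $k_0$, so that $|X|\le C(k_0)\delta^{-2}\cE$.

\smallskip

Let $x\in I_0\setminus X$. We prove by induction that every $I_h=I_h(x)$ is good. For $h=0$ this was noted after \eqref{top}. Suppose that $I_0,\dots,I_{h_*}$ are good, and fix $n\in[0,N]$.

Let $h_k\le\infty$ be the least $h$ for which some $(I',m)\in\cP_k$ has $I'\supset I_h$ and $|n-m|\le2^{k+2+h}$. By the choice of $x$ we have $h_{k_0}=\infty$. For $n'\in[0,N]$,
\begin{equation}\label{quiet}
s(I_{h'},n')\le\delta_k\quad\text{if }h'\le h<\min(h_k,h_*)\text{ and }|n'-n|\le2^h.
\end{equation}
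Indeed, otherwise \eqref{maximal}, applied to $(I_{h'},n')$, would give $h_k\le h$.

Put $a_k=\min(h_*,h_{k_0},\dots,h_k)$. This sequence is nonincreasing and starts at $h_*$. We claim that
\begin{equation}\label{link}
\norm{S_n(z_{a_k})-S_n(z_{a_{k+1}})}\le Ck\delta_k.
\end{equation}
By \eqref{quiet} and \eqref{osc}, each step from $z_h$ to $z_{h+1}$ with $h<a_k$ changes $S_n$ by $O(\delta_k)$. This proves \eqref{link} if $a_k-a_{k+1}\le2k+3$. Otherwise $a_{k+1}=h_{k+1}$, and it remains to compare $S_n$ at $z_{h'}$ and $z_{h''}$, where
\begin{equation*}
h'=a_{k+1}+2k+3\le h''=a_k-1.
\end{equation*}
Take $(I',m)\in\cP_{k+1}$ from the definition of $h_{k+1}$, so that $|n-m|\le2^{h'-k}$. Lemma~\ref{frames}(iii) at the point $z_{h'-k}$, with $b=\delta$, gives
\begin{equation*}
\norm{S_n(z_{h''})-S_n(z_{h'})}\le C\norm{S_m(z_{h''})-S_m(z_{h'})}+C\delta_k.
\end{equation*}
By \eqref{quiet}, $s(I_h,m)\le\delta_k$ for all $h\le h''$. Since $x\notin X(I',m,\delta_k,C_1k)$, the norm on the right is at most $2C_1k\delta_k$. This proves \eqref{link}.

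If $h<\lim a_k$, then $s(I_h,n)=0$ by \eqref{quiet}, and so $S_n(z_{h+1})=S_n(z_h)$. Summing \eqref{link} over $k$, and using $S_n(z_0)=Q\Theta+O(\sqrt\cE)$, we obtain
\begin{equation*}
\norm{S_n(z_{h_*})-Q\Theta}\le C(c_0+k_02^{-k_0})\delta,\qquad0\le n\le N.
\end{equation*}
Here $C$ does not depend on $c_0$, $k_0$ or $h_*$. Choose $k_0$ large and $c_0$ small. Then \eqref{S} and Lemma~\ref{frames}(ii) give $\beta\le\delta$ on $R_3(I_{h_*+1})$, and the induction is complete.

\smallskip

Thus $\beta(x+iy)\le\delta$ for $0<y\le1$. Let $y\to0$ along a sequence for which $F_0,\dots,F_N$ converge. By Lemma~\ref{frames}(i), the limits satisfy $F_n^{-1}M_n(x)F_{n-1}\in\cU$, so $T_n(x)\in F_n\,\cU F_0^{-1}$. This gives (a) below. Let $E^-$ be the sum of those $E_j$ on which $Q=-\bdone$. The same lemma, applied to the subspace $M_{N,0}E^-=F_0E^-$, gives (b).
\begin{itemize}
\item[(a)] $\sup_n\dist(T_n(x),\cU)\le C\delta$.
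\item[(b)] For each $0<y\le1$ there is a graph over $E^-$, of slope at most $\delta$, on which $\norm{T_n(x+iy)v}\le Ce^{-cny}\norm v$ for all $n$.
\end{itemize}

We now remove \eqref{small}. If $\sqrt\cE>c_0\delta$, take $X=I_0$. The case $\cE=0$ is trivial. Otherwise replace $M_n$ by $\Delta$ for $n>N$, let $X_N$ be the resulting exceptional set, and put $X=\liminf X_N$. In all cases $|X|\le C\delta^{-2}\cE$, by Fatou's lemma in the last one. A point $x\notin X$ avoids infinitely many $X_N$, so (a) holds, and (b) holds by compactness. Taking $\delta=c\lambda$ proves \eqref{weak}.

Finally, choose $n_1<n_2<\cdots$ with $\sum_{n>n_k}\eps_n^2\le8^{-k}$. By the Borel--Cantelli lemma, for almost every $x\in I_0$,
\begin{equation}\label{tails}
\text{(a) and (b) hold for }(M_n)_{n>n_k}\text{ with }\delta=2^{-k},\text{ for all large }k.
\end{equation}
For $n_k<n\le n_{k+1}$ write $M_{n_k,n}(x)=U_n'(\bdone+O(2^{-k}))$ with $U_n'\in\cU$, and define recursively $U_n=U_n'U_{n_k}$. Then $U_n^{-1}T_n=(\bdone+O(2^{-k}))U_{n_k}^{-1}T_{n_k}$, so $U_n^{-1}T_n$ converges.
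\end{proof}

In the applications we need the following normalization. Suppose that $G(z)$ is holomorphic, close to $Q$, and Hermitian for real $z$. Then $Z=(QG)^{-1/2}$, defined by the binomial series, is holomorphic, and $Z^*=QZQ$ for real $z$. Hence
\begin{equation}\label{normalize}
Z=\bdone+O(\norm{G-Q}),\qquad Z^*GZ=Q\ \text{ for real }z.
\end{equation}

In terms of $\xi_n=(u_{n+1},A_n^*u_n)$, equation \eqref{eq} at a complex energy $z$ reads
\begin{equation*}
\xi_n=\begin{pmatrix}A_n^{-1}(z-B_n)&-A_n^{-1}\\A_n^*&\bdnot\end{pmatrix}\xi_{n-1}.
\end{equation*}
The current equals $\xi_n^*\cQ\xi_n$ for a fixed Hermitian matrix $\cQ$ of signature $(l,l)$, and the $n$-th step increases it by $2y\norm{u_n}^2$. Let $\cM(z)$ be the transfer matrix of $J^0$ over one period. We may take $N_0\ge2$. Then $\cM^*\cQ\cM-\cQ$ is zero for $y=0$ and positive definite for $y>0$. The next lemma is standard Floquet--Krein theory.

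\begin{lemma}\label{floquet}
Let $x_0$ be real and outside a countable set. In a disc $\cO$ centered at $x_0$, the spectral subspace of $\cM(z)$ for the eigenvalues that are unimodular at $x_0$ has a holomorphic basis $\Xi(z)$ such that $\cM\Xi=\Xi\Delta$, and $\Xi^*\cQ\Xi=Q$ for real $z$. Here $\Delta,Q$ are as in \eqref{Delta}, and $Q$ has signature $(r,r)$ for some $r$. Of the other eigenvalues, $l-r$ lie inside the unit circle and $l-r$ outside.
\end{lemma}

\begin{proof}
Off a finite set, the distinct eigenvalues of the matrix polynomial $\cM$ and their Riesz projections are locally holomorphic. For real $z$ the spectrum is symmetric in the unit circle. So an eigenvalue that is unimodular at $x_0$ has the form $e^{-i\theta(z)}$ with $\theta$ real on the real line. There are no unimodular eigenvalues for $y>0$, so $\theta$ is not constant. Excluding countably many $x_0$, we may assume that $\theta'(x_0)\ne0$, and that two such functions with equal derivatives at $x_0$ differ by a constant.

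Suppose $\theta'(x_0)>0$. For $y>0$ we have $\cM^{-k}\to\bdnot$ on the generalized eigenspace, so $\cQ\ge0$ on it. By continuity this holds for $y=0$ too. For real $z$, the generalized eigenspaces of eigenvalues $\rho,\rho'$ are $\cQ$-orthogonal unless $\bar\rho\rho'=1$. So $\cQ$ is nondegenerate, and hence positive definite, on our eigenspace. Therefore $\cM$ acts on it as a scalar, first for real $z$ and then for all $z\in\cO$. If $\theta'(x_0)<0$, the same holds with $\cQ$ negative definite.

Choose bases of these eigenspaces at $x_0$ that are orthonormal for $\pm\cQ$. Continue them by the Riesz projections, apply \eqref{normalize} in each eigenspace, and order them by decreasing $\theta'(x_0)$. This gives $\Xi$. For real $z$, the form $\cQ$ vanishes on each of the spectral subspaces for the inside and the outside of the circle, and it is nondegenerate on their sum. This gives the dimensions and the signature.
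\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
It suffices to work near a point $x_0$ as in Lemma~\ref{floquet}. Shrink $\cO$ and complete $\Xi$ to a holomorphic basis in which $\cM=\cM_+\oplus\Delta\oplus\cM_-$, where
\begin{equation*}
\norm{\cM_+^{-1}}\le1-c,\qquad\norm{\cM_-}\le1-c,\qquad\norm{\Delta^{\pm1}}\le1+c/2.
\end{equation*}
By \eqref{l2}, the transfer matrix of $J$ over the $k$-th period is $\cM_k=\cM+O(\eps_k)$ in $\cO$, with $(\eps_k)\in\ell^2$. Omitting finitely many periods, we may assume that $\sup\eps_k$ is small.

We now argue as in the construction of $E_{j,n}$, with these three blocks. Propagate the first block, and the sum of the first two, forward from the initial period. Propagate the last block, and the sum of the last two, backward from period $K$. By \eqref{graph} all slopes at period $k$ are $O(\tilde\eps_k)$, uniformly in $\cO$ and $K$. Let $K\to\infty$ along a subsequence, using Montel's theorem, and take intersections. We get three invariant holomorphic families of subspaces, which are graphs of slope $O(\tilde\eps_k)$ over the three blocks. The first is uniformly expanded and the last is uniformly contracted. They define $\cV_+,\cV_0,\cV_-$, and (i) follows.

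The middle subspace has a holomorphic basis $\Xi_k=\Xi+O(\tilde\eps_k)$. Applying \eqref{normalize} to $G(z)=\Xi_k(\bar z)^*\cQ\Xi_k(z)$, we may assume that $\Xi_k^*\cQ\Xi_k=Q$ for real $z$. Define $M_k$ by $\cM_k\Xi_{k-1}=\Xi_kM_k$. These matrices satisfy the hypotheses of Theorem~\ref{thm4}. (If $r=0$, this step is not needed.) Since $\Delta(x)\in\cU$, for almost every $x$ near $x_0$ we can write
\begin{equation}\label{asymp}
T_k(x)=\Delta(x)^kU_k(W+o(1)),\qquad U_k\in\cU,\quad W^*QW=Q.
\end{equation}
From $M_k\to\Delta$ we get $U_{k+1}-U_k\to\bdnot$. The sequences $\Xi\Delta^kv$ are the elements of $\cB(x)$, sampled once per period, and under this identification $\cU$ is the group of phases. So \eqref{asymp} is (ii) along multiples of $N_0$. The other $n$ follow because $A_n-A_n^0$ and $B_n-B_n^0$ tend to $\bdnot$.

For $y>0$, the $\ell^2$ solutions form an $l$-dimensional space. It is spanned by the columns of the Weyl solution $\Psi(z)$, for which $\Psi_0=-\bdone$ and $\Psi_1=\int(t-z)^{-1}d\mu(t)$. For almost every $x$ the limit $\Psi(x+i0)$ exists, and the matrix of the current on its columns is $-2\pi w(x)$.

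Let $x$ also satisfy \eqref{tails}. By (b) and a count of dimensions, the $\ell^2$ solutions at $x+iy$ are the sum of $\cV_-$ and an $r$-dimensional subspace of $\cV_0$. At period $n_k$ this subspace has slope at most $2^{-k}$ over $E^-$. Let $y\to0$, then let $k\to\infty$ and use \eqref{asymp}. We find that
\begin{equation}\label{weyl}
\text{the columns of }\Psi(x+i0)\text{ span }\cV_-\oplus W^{-1}E^-.
\end{equation}
The current is negative definite on $W^{-1}E^-$, and $\cV_-$ is orthogonal to all bounded solutions. Hence $\rank w(x)=r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
All three types have $A_n\to\bdone$, so the unitaries relating them satisfy $\sigma_{n+1}-\sigma_n\to\bdnot$ and can be absorbed into $U_n^\pm$. We may therefore take $J$ of type $1$. Then $\norm{A_n-\bdone}\le\norm{A_n^2-\bdone}$, and Theorem~\ref{thm1} applies with $A_n^0=\bdone$, $B_n^0=\bdnot$.

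For $x=2\cos\theta$ we have $r=l$. There are two spaces $\cB_j$. They consist of the waves $e^{\pm in\theta}v$, whose current is $\pm2\sin\theta\norm v^2$. By \eqref{weyl}, $W$ maps $\Psi(x+i0)$ to $e^{-in\theta}K$ for some matrix $K$. It maps the matrix solution $p_{n-1}(x)^*$ to some $e^{in\theta}K_++e^{-in\theta}K_-$. Moreover, $W$ preserves the form $-i(v_n^*A_nu_{n+1}-v_{n+1}^*A_n^*u_n)$. Evaluating this form at $n=0$ on our two solutions, we get
\begin{equation*}
\sin\theta\,K^*K=\pi w,\qquad K_+^*K_+=K_-^*K_-,\qquad-2\sin\theta\,K^*K_-=i\bdone.
\end{equation*}
Thus $K_\pm^*K_\pm=(4\pi\sin\theta\,w)^{-1}$, and $K_\pm^*$ is $(4\pi\sin\theta\,w)^{-1/2}$ times a unitary matrix. It remains to take adjoints in Theorem~\ref{thm1}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Fix a real $x_0\notin\{\lambda_j\}$, and let $\Pi^\perp=\sum_{\lambda_j>x_0}\Pi_j$. Put $k_j=\sqrt{z-\lambda_j}$ for $\lambda_j<x_0$, and $\kappa=(H-z)^{1/2}$ on $\Ran\Pi^\perp$. Choose $\gamma>0$ and a small disc $\cO$ centered at $x_0$ in which $\real\kappa\ge2\gamma$ and $|\imag k_j|\le\gamma/2$. Replace $V$ by $0$ to the left of a distant point, so that the square summable sequence $\eps_n=\int_{n-1}^n\norm V$ is uniformly small.

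Solutions on $\mathbb{R}$ at energy $z$ that are $O(e^{\gamma|t|})$ are exactly the solutions, with this growth, of $u=u^0+\cK_nVu$. Here $n$ is any integer, $v_j^\pm\in\Ran\Pi_j$, and
\begin{align*}
u^0(t)&=\sum_{\lambda_j<x_0}\sum_\pm(2k_j)^{-1/2}e^{\pm ik_j(t-n)}v_j^\pm,\\
(\cK_nf)(t)&=\sum_{\lambda_j<x_0}\int_n^t\frac{\sin k_j(t-s)}{k_j}\Pi_jf(s)\,ds-\int_{\mathbb{R}}\frac{e^{-\kappa|t-s|}}{2\kappa}\Pi^\perp f(s)\,ds.
\end{align*}
For the norm $\sup_te^{-\gamma|t-n|}\norm{u(t)}$, we have $\norm{\cK_nV}\le C\sup_k\eps_k\le\frac12$. So, for each $n$, these solutions are parametrized holomorphically by the vector $v_n=(v_j^\pm)$. The integral equation gives $v_n=M_nv_{n-1}$, where $M_n=\Delta+O(\eps_n)$ and $\Delta$ multiplies $v_j^\pm$ by $e^{\pm ik_j}$. It also gives
\begin{equation*}
\norm{\Pi^\perp u(t)}+\norm{\Pi^\perp u'(t)}\le C\tilde\eps_n\norm{v_n},\qquad|t-n|\le1.
\end{equation*}

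For real $z$ the current $-2\imag(u^*u')$ is constant in $t$. Its matrix in the coordinates $v_n$ extends holomorphically, by pairing solutions at $z$ and $\bar z$. This matrix is $Q+O(\tilde\eps_n^2)$, where $v^*Qv=\sum_j(\norm{v_j^-}^2-\norm{v_j^+}^2)$. The numbers $\pm k_j'(x_0)$ are distinct and nonzero, so $\Delta$ and $Q$ are of the form \eqref{Delta}. After the change of coordinates \eqref{normalize}, Theorem~\ref{thm4} applies and gives \eqref{asymp} for almost every $x$ near $x_0$. This proves the asymptotics for the solutions just constructed, with arbitrary $c_j^\pm$.

Now let $u$ be any polynomially bounded solution at such an $x$. Let $\chi$ be a smooth function that vanishes to the left of a distant point and equals $1$ near $+\infty$. Then $\chi u=u^0+\cK_n(V\chi u+f)$ for suitable $v_n$, where $f=2\chi'u'+\chi''u$ has compact support. In the weighted norm above, $\cK_nf=O(e^{-\gamma n})$. Hence, in that norm, $\chi u$ differs by $O(e^{-\gamma n})$ from the constructed solution with the same $v_n$. In particular $v_{n+1}=M_{n+1}v_n+O(e^{-\gamma n})$. Since $T_n^{\pm1}$ are bounded, $T_n^{-1}v_n$ converges, and $u$ has the stated asymptotics.
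\end{proof}

\begin{example}
Let $l=2$ and
\begin{equation*}
A_n=A_n^0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad B_n^0=\bdnot,\qquad B_n=\frac{(-1)^{n-1}}n\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation*}
For $x=2\cos\theta\in(-2,2)$, $x\ne0$, the four Floquet multipliers $e^{\pm i\theta}$, $-e^{\pm i\theta}$ are distinct, but there are only two velocities. The unitaries $\sigma_n=\diag(1,(-1)^{n-1})$ make $J$ equivalent to a matrix that splits, along the vectors $(1,\pm1)$, into scalar operators with potentials $\pm1/n$. These potentials have bounded variation, so the scalar equations have the WKB solutions $\exp(in\theta\pm i\alpha\log n)+o(1)$, where $\alpha=1/(2\sin\theta)$. Hence \eqref{eq} has the solution
\begin{equation*}
u_n=e^{in\theta}\begin{pmatrix}\cos(\alpha\log n)\\i(-1)^{n-1}\sin(\alpha\log n)\end{pmatrix}+o(1).
\end{equation*}
At every such energy, the current passes back and forth forever between two Bloch waves with different multipliers. So the waves in Theorem~\ref{thm1} must be grouped by velocity, not by multiplier.
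\end{example}

\appendix
\section{Proof of the singular value lemma}

\begin{proof}[Proof of Lemma~\ref{key}]
Since $M^*QM-Q$ is positive definite, the forms $Q$ and $M^*QM$ can be diagonalized simultaneously. So there is a basis $v_1,\dots,v_d$ with
\begin{equation*}
v_a^*Qv_b=q_a\delta_{ab},\qquad(Mv_a)^*Q(Mv_b)=q_a\rho_a\delta_{ab},\qquad q_a(\rho_a-1)>0.
\end{equation*}
The two forms have the same signature, so all $\rho_a$ are positive. They are the eigenvalues of $M^\#M$, and we can order them so that $\rho_1\ge\dots\ge\rho_{d_+}>1>\rho_{d_++1}\ge\dots\ge\rho_d$.

For $m=d_+$ there is nothing more to prove. The matrix $M^{-1}$ is expanding for $-Q$, and its numbers $\rho$ are the $\rho_a^{-1}$. This reduces the case $m>d_+$ to the case $m<d_+$. So let $k=d_+-m>0$. We claim that
\begin{equation}\label{min}
L_m(M)=\min_X\ \log\frac{\det(X^*M^*QMX)}{\det(X^*QX)},
\end{equation}
where $X$ runs over the $d\times k$ matrices with $X^*QX>0$. Equality holds for $X=(v_{m+1},\dots,v_{d_+})$. For general $X$, let $1\le j\le k$ and $b=d_++1-j$. Every $j$-dimensional subspace of $\Ran X$ contains a nonzero vector $v=\sum c_av_a$ with $c_a=0$ for $b<a\le d_+$. For this vector,
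\begin{equation*}
(Mv)^*Q(Mv)-\rho_b\,v^*Qv=\sum_aq_a(\rho_a-\rho_b)|c_a|^2\ge0.
\end{equation*}
By the min--max principle, the $j$-th smallest eigenvalue of $X^*M^*QMX$ relative to $X^*QX$ is at least $\rho_{d_++1-j}$. This proves \eqref{min}. If $X$ is admissible in \eqref{min}, then so is $MX$, and superadditivity follows.

Now let $M(z)$ be holomorphic and expanding. Continuity of $L_m(M(z))$ is clear. Fix $z_0$. Multiplying $M(z)$ on both sides by constant matrices that preserve $Q$ does not change $L_m$, so we may assume $M(z_0)=\diag(\sqrt{\rho_1},\dots,\sqrt{\rho_d})$. Let $\iota$ be the $d_+\times k$ matrix formed by the last $k$ columns of the identity. For $z$ near $z_0$ take
\begin{equation*}
X(z)=\begin{pmatrix}(M(z)_{[d_+]})^{-1}\iota\\\bdnot\end{pmatrix}.
\end{equation*}
Then $X^*QX=X^*X>0$. The upper block of $MX$ is $\iota$, so $\bdnot<X^*M^*QMX\le\bdone$. By \eqref{min},
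\begin{equation*}
L_m(M(z))\le-\log\det(X^*X)\le-2\log\big|\det\big(\iota^*(M(z)_{[d_+]})^{-1}\iota\big)\big|.
\end{equation*}
The right-hand side is harmonic near $z_0$ and equals the left-hand side at $z_0$. Hence the mean of $L_m(M(z))$ over small circles about $z_0$ is at most its value at $z_0$. Since $z_0$ was arbitrary, the function is superharmonic.
\end{proof}

\end{document}
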